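\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareFontFamily{U}{rcjhbltx}{}
\DeclareFontShape{U}{rcjhbltx}{m}{n}{<->s*[1.2]rcjhbltx}{}
\DeclareSymbolFont{hebrewletters}{U}{rcjhbltx}{m}{n}
\DeclareMathSymbol{\tsadi}{\mathord}{hebrewletters}{118}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\KK}{\mathrm{K}}
\newcommand{\TT}{\mathrm{T}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\Km}{\KK^{[m]}}
\newcommand{\Kzm}{\KK_{[m]}}
\newcommand{\tsadim}{\tsadi^{[m]}}
\newcommand{\Lseg}{L^{\mathrm{seg}}}
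\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spm}{\mathcal{S}_m^{(p)}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\cMU}{\widehat{\MU}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\unit}{\mathbf{1}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{The Chromatic Decomposition of\\ Higher Semiadditive Algebraic K-Theory}
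\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ben-Moshe and Schlank conjectured that the $m$-semiadditive algebraic K-theory of a $\TT(n)$-local ring spectrum is its $\TT(n+1)$-localized K-theory, for every $m\geq1$.
We prove that it is always the product of the latter with $\TT(k)$-local spectra for $k\leq n$.
For $m>n$ the extra factors vanish if the ring has higher $p$-th roots of unity, which proves the conjecture for $p=2$ and $m>n$.
For all $m$ they vanish on algebras over complex orientable $\mathbb{E}_2$-rings.
In contrast, we show that the conjecture fails for the $\KK(n)$-local sphere, $n\geq 1$, whenever $p$ is odd or $m<n$.
The positive results rest on a weak Quillen--Lichtenbaum theorem that holds for every $L_n^f$-local category.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{Redshift and Higher Descent}

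The redshift philosophy of Ausoni and Rognes predicts that algebraic K-theory raises chromatic height by one, and that it has good descent properties at the top height.
We shall use the following forms of these predictions.
The first is due to Clausen--Mathew--Naumann--Noel, who also proved the second for classifying spaces of finite $p$-groups.
The general case of the second is due to Ben-Moshe--Carmeli--Schlank--Yanovski.

\begin{thm}[{\cite[Theorems A and C]{CMNN}, \cite[Theorem A]{BMCSY}}]\label{known}
\leavevmode
\begin{enumerate}
\item If $R\in\CAlg(\Sp)$ and $L_{\TT(k)}R=0$, then $L_{\TT(k+1)}\KK(R)=0$.
\item On $L_n^f$-local categories, $n\geq0$, the functor $L_{\TT(n+1)}\KK$ preserves limits indexed by $\pi$-finite $p$-spaces.
\end{enumerate}
\end{thm}

\subsubsection{Semiadditive K-Theory}

Rather than obtaining descent by localizing, Ben-Moshe--Schlank \cite{BMS} impose it universally.
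For a stable category $\CC$ with colimits indexed by $m$-finite $p$-spaces, they form $\Km(\CC)$ from the functor $A\mapsto\KK(\CC^A)$ by forcing the Segal condition.
The result lives in $\tsadim$, the universal $p$-local stable $m$-semiadditive presentable category, which for $m \geq 1$ contains every $\Sp_{\TT(k)}$ as a smashing localization.
For a $\TT(n)$-local ring spectrum $R$, they define $\Km(R)$ using the dualizable $\TT(n)$-local $R$-modules.
No height is singled out in this construction, and they conjectured that it finds the height $n+1$ by itself.

\begin{conj}[{\cite[Conjecture 1.4]{BMS}}]\label{conj}
If $R\in\Alg(\Sp_{\TT(n)})$ and $m\geq1$, then $\Km(R)\cong L_{\TT(n+1)}\KK(R)$.
\end{conj}

Their redshift theorems say that for $m>n$ the object $\Km(R)$ has semiadditive height at most $n+1$, and exactly $n+1$ if $R$ has (height $n$) $p$-th roots of unity \cite[Theorems A and B]{BMS}.
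They ask whether the roots of unity are needed \cite[Question 1.3]{BMS}.
They prove Conjecture \ref{conj} for $n=0$, and for $m=1$ when $R$ is an algebra over the Hahn--Wilson form of $\widehat{\mathrm{E}(n)}$.
By \cite{BMCSY}, the latter case extends to all $m$, and the conjecture holds for every $R$ after $\TT(n+1)$-localization.

Two things could thus go wrong.
The object $\Km(R)$ might have parts of lower height.
It might also have a part that no $\TT(k)$ detects, as semiadditive height does not force telescopic locality: Yuan \cite{Yuan} lifted the $p$-complete sphere to an object of semiadditive height $1$.
A conjecture of Schlank would exclude such objects under an orientability hypothesis, see \cite[Conjecture 1.2]{Myers}; we do not use it.
We show that the second problem never occurs, and that the first one does.

\subsubsection{The Chromatic Decomposition}

Let $n\geq1$ and $1\leq m\leq\infty$, and write $X_{\TT(k)}$ for the localization of $X\in\tsadim$ to $\Sp_{\TT(k)}$.

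\begin{theorem}[Theorem \ref{decomposition}]\label{A}
For every $R\in\Alg(\Sp_{\TT(n)})$ there is a natural equivalence
\[
\Km(R)\cong \Km(R)_{\TT(0)}\times\cdots\times\Km(R)_{\TT(n)}\times L_{\TT(n+1)}\KK(R).
\]
\end{theorem}

This turns the conjecture into a question about the first $n+1$ factors, which can often be settled by computing cardinalities.

\begin{theorem}[Theorems \ref{roots} and \ref{oriented}]\label{B}
Let $R\in\Alg(\Sp_{\TT(n)})$. Then $\Km(R)\cong L_{\TT(n+1)}\KK(R)$ in each of the following cases.
\begin{enumerate}
\item $R$ has (height $n$) $p$-th roots of unity, and either $m>n$, or $m=n$ is odd.
\item $R$ is an algebra over a complex orientable $\TT(n)$-local $\mathbb{E}_2$-ring, and $m$ is arbitrary.
\end{enumerate}
If $R$ has (height $n$) $p$-th roots of unity and $m=n$ is even, the equivalence holds after $p$-completion.
\end{theorem}

The hypothesis on roots of unity is automatic at $p=2$.
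At odd primes it holds after a Galois extension of degree $p-1$, and this extension cannot be avoided.

\begin{theorem}[Theorem \ref{counterexample}]\label{C}
Assume that $p$ is odd or that $m<n$, and let $R$ be $\Sph_{\TT(n)}$ or $\Sph_{\KK(n)}$. Then
\[
\Km(R)_{\TT(1)}\neq0.
\]
\end{theorem}

In particular, \cite[Question 1.3]{BMS} has a negative answer at every odd prime and every positive height.
Together, Theorems \ref{B} and \ref{C} determine the range in which the conjecture holds $p$-adically.

\begin{corollary}\label{D}
The equivalence $\Km(R)^\wedge_p\cong L_{\TT(n+1)}\KK(R)$ holds for all $R\in\Alg(\Sp_{\TT(n)})$ if and only if $p=2$ and $m\geq n$.
In this range the completion can be omitted, except possibly when $m=n$ is even.
\end{corollary}

We leave two points open. The first is all that remains of Conjecture \ref{conj}.

\begin{question}
Does the rational factor $\Km(R)_{\TT(0)}$ vanish when $p=2$ and $m=n$ is even?
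In the situation of Theorem \ref{C}, is $\Km(R)_{\TT(k)}$ non-zero for $2\leq k\leq n$?
\end{question}

\subsubsection{A Weak Quillen--Lichtenbaum Theorem}

In \cite{BMS}, non-telescopic parts are excluded by the Quillen--Lichtenbaum property, which says that $\KK(R)\otimes F(n+2)$ is bounded above for a finite spectrum $F(n+2)$ of type $n+2$.
This is known for special rings, such as $\mathrm{BP}\langle n\rangle$ \cite{HW} and the $\KK(1)$-local sphere at $p\geq5$ \cite{BHLS}.
What we need is a statement covering $\Sph_{\TT(n)}$, and a weaker conclusion is enough.
Call a spectrum \emph{$\Fp$-nilpotent} if it lies in the thick subcategory generated by the $\Fp$-module spectra.

\begin{theorem}[Theorem \ref{weak-QL}]\label{E}
Let $n\geq0$ and let $R$ be a commutative ring spectrum such that $R\otimes F(n+1)$ is bounded above, for example $R=L_n^f\Sph$.
Then $\KK(\CC)\otimes F(n+2)$ is $\Fp$-nilpotent for every $\Perf(R)$-linear category $\CC$.
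\end{theorem}

Thus the fiber of $\KK(\CC)_{(p)}\to L_{n+1}^f\KK(\CC)$ is built from Eilenberg--MacLane spectra.
The main input is a theorem of Bruner--Rognes \cite{BR}, which produces infinite cycles in the homological homotopy fixed point spectral sequence of $\THH$.
Its relevance to redshift was explained by Rognes \cite{Rognes}, and Angelini-Knoll--Quigley \cite{AKQ} and Angelini-Knoll--Salch \cite{AKS} used Margolis homology along the same tower to prove the vanishing of Morava K-theories in specific examples.
Our observation is that, with no computation of $\THH$, a single finite spectrum turns every stage of the tower into an Eilenberg--MacLane spectrum.

\subsection{Organization}

In Section \ref{sec-QL} we prove Theorem \ref{E}. This section does not involve higher semiadditivity.

In Section \ref{sec-dec} we deduce Theorem \ref{A}, and show that the lower factors vanish under the hypotheses of Theorem \ref{B}.

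In Section \ref{sec-counter}, which does not depend on Theorems \ref{A} and \ref{E}, we prove Theorem \ref{C}.

\subsection{Conventions}

We fix a prime $p$, say category for $\infty$-category, and use higher semiadditivity in the $p$-typical sense of \cite{BMS}.
\begin{enumerate}
\item $F(k)$ is a finite $p$-local spectrum of type $k$, and $\TT(0)=\QQ$. Commutative means $\mathbb{E}_\infty$.
\item A small stable category is \emph{$L_n^f$-local} if it is idempotent complete with $L_n^f$-local mapping spectra. Such a category is $\Perf(L_n^f\Sph)$-linear. We write $\CC_\QQ=\CC\otimes\Perf(\QQ)$ for the category obtained by rationalizing the mapping spectra and idempotent completing.
\item $\Spm$ is the category of $m$-finite $p$-spaces. For $A\in\Spm$, the cardinality $|A|$ is the natural endomorphism $X\to\lim_AX\cong\colim_AX\to X$ of the objects of an $m$-semiadditive category.
\item For $R\in\Alg(\Sp_{\TT(n)})$, we let $\CC_R\subset\LMod_R(\Sp_{\TT(n)})$ be the left dualizable modules, so that $\Km(R)=\Km(\CC_R)$. If $M\in\CC_R$ then $M\otimes F(n)$ is compact, hence perfect. So $\CC_R/\Perf(R)$ is $L_{n-1}^f$-local, and $L_{\TT(n+1)}\KK(R)\cong L_{\TT(n+1)}\KK(\CC_R)$ by Theorem \ref{known}(1), as in \cite[Proposition 4.15]{CMNN}.
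\end{enumerate}

\section{Nilpotence of Algebraic K-Theory}\label{sec-QL}

In this section we prove Theorem \ref{weak-QL}.
We first give a homological criterion for a ring spectrum to become an $\Fp$-module after tensoring with a prescribed finite spectrum.
We then verify it uniformly along the tower defining $\TC^-$, and pass to K-theory by trace methods.

The $\Fp$-nilpotent spectra form a thick tensor ideal.
Consequently, if $Y$ is a ring spectrum and $Y\otimes V$ is $\Fp$-nilpotent, then so is $M\otimes V$ for every $Y$-module $M$, since it is a retract of $Y\otimes M\otimes V$.

\subsection{A Homological Criterion}

We write $H_*$ for mod $p$ homology, $\cA$ for the Steenrod algebra and $\cA_*=H_*\Fp$ for its dual.
Let $\xi_t,\tau_t$ be Milnor's generators and $\zeta_t,\bar\tau_t$ their conjugates.
At $p=2$ we put $\bar\tau_k=\zeta_{k+1}$, so that $\bar\tau_k$ has degree $2p^k-1$ at all primes.
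The Milnor primitive $Q_k$ acts on homology as a derivation of degree $-(2p^k-1)$, and $Q_k\bar\tau_k=\pm1$.

\begin{defn}
A map of commutative ring spectra $Y\to\Fp$ is \emph{$d$-full} if the composite of $H_*Y\to\cA_*$ with the projection to the indecomposables of $\cA_*$ is surjective in all degrees $\geq d$.
\end{defn}

\begin{lem}\label{criterion}
For every $d$ there is a non-zero finite $p$-torsion spectrum $V_d$ with the following property.
If $Y$ is a bounded below commutative ring spectrum, $Y\to\Fp$ is $d$-full, and the kernel of $H_0Y\to\Fp$ is nilpotent, then $Y\otimes V_d$ admits the structure of an $\Fp$-module.
\end{lem}

\begin{proof}
Let $B$ range over the monogenic quotient Hopf algebras of $\cA_*$ given by
\[
\Fp[\xi_t]/(\xi_t^{p^t})\quad(t\geq1),\qquad\qquad \Lambda(\tau_t)\quad(t\geq0,\ p\text{ odd}).
\]
Their duals $B^\vee\subset\cA$ contain the operations $P^s_t$ with $s<t$, and the operations $Q_t$, respectively.
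By Adams--Margolis \cite{AM} and Moore--Peterson \cite{MP} (see also \cite[Chapter 19]{Margolis}), a bounded below $\cA$-module is free if its Margolis homology with respect to each of these operations vanishes.
In particular, it is free if it is projective over every $B^\vee$.

Only finitely many $B$ have their generator in degree $<d$, and their duals lie in some finite subalgebra $\cA(l)$.
By Mitchell \cite{Mitchell}, there is a non-zero finite $p$-local spectrum $V_d$ whose cohomology is free over $\cA(l)$.
It is torsion because $Q_0\in\cA(l)$.

Let $B$ have its generator in degree $\geq d$. We claim that $H_*Y$ is projective over $B^\vee$.
By assumption, the ring map $H_*Y\to B$ hits the generator, so there is a class $y$ mapping to the top class of $B$.
Let $\lambda$ span the top degree of $B^\vee$.
Then $\lambda y\in H_0Y$ is $B^\vee$-invariant and has non-zero image in $\Fp$, so it is an invariant unit.
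Dividing $y$ by it, we may assume that $\lambda y=1$.
The unit $\Fp\to H_*Y$ therefore factors through a shift of the free module $B^\vee$.
Hence $H_*Y$ is a retract of a shift of $H_*Y\otimes B^\vee$, which is free.

Put $Z=Y\otimes V_d$.
Over a finite dimensional Hopf algebra, the projective modules form a tensor ideal closed under duals.
So $H^*Z$ is projective over every $B^\vee$, and is thus free over $\cA$.

As $Z$ need not be of finite type, we spell out the last step.
Since $H_*Z$ is bounded below, the degreewise dual of its cobar complex is the bar complex of $H^*Z$. Hence $\mathrm{Ext}^1_{\cA_*}(\Fp,H_*Z)=0$.
Let $P\subset H_*Z$ be the comodule primitives.
A linear retraction $H_*Z\to P$ defines a map $Z\to\Fp\otimes Z\to HP$, where $HP$ is the $\Fp$-module with homotopy groups $P$.
The induced map $H_*Z\to\cA_*\otimes P$ is bijective on primitives.
Its kernel therefore has no primitives, and neither does its cokernel, by the vanishing of $\mathrm{Ext}^1$.
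Being bounded below, both are zero.
Thus $Z\to HP$ is a homology isomorphism of bounded below spectra killed by a power of $p$, and hence an equivalence.
\end{proof}

The following lemma supplies one indecomposable. Power operations will supply the rest.

\begin{lem}\label{seed}
Let $r\to\Fp$ be a map of commutative ring spectra, and assume that $r\otimes F$ is bounded above for some non-zero finite $p$-torsion spectrum $F$.
Then for some $k$ there is a class $x\in H_{2p^k-1}(r)$ whose image in $\cA_*$ is indecomposable.
\end{lem}

\begin{proof}
The unit map $F\to r\otimes F$ factors through $Z=\tau_{\leq N}F$ for some $N$.
The spectrum $Z$ is a finite extension of shifts of $\Fp$.
As $\cA$ is coherent, $H^*Z$ is finitely presented, and so has the form $\cA\otimes_{\cA(l)}M$ for some $l$ and a finite $\cA(l)$-module $M$.
It therefore has a finite filtration by shifts of $\cA\otimes_{\cA(l)}\Fp$.
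For $k>l$, the dual of the latter module is a comodule subalgebra of $\cA_*$ containing $\bar\tau_k$, and multiplication by $\bar\tau_k$ contracts it with respect to $Q_k$.
Hence $H_*Z$ is $Q_k$-acyclic for all $k>l$.

Choose $k>l$ so large that $Q_k$ vanishes on $H_*F$, and choose a non-zero $a\in H_*F$.
The image of $a$ in $H_*Z$ is a $Q_k$-cycle, hence a boundary.
So $1\otimes a\in H_*r\otimes H_*F$ is in the image of $Q_k=Q_k\otimes1$.
Applying a linear functional on $H_*F$ sending $a$ to $1$, we find $x\in H_*r$ with $Q_kx=1$.
As $Q_k$ kills the decomposables of $\cA_*$ in degree $2p^k-1$, the image of $x$ is indecomposable.
\end{proof}

\subsection{Topological Cyclic Homology}

For a homology class $x$ of degree $2p^k-1$ of a commutative ring spectrum, we write
\[
Dx=\begin{cases}Q^{p^k}x& p\text{ odd},\\ Q^{2^{k+1}}x& p=2\end{cases}
\]
for the Dyer--Lashof operation landing in degree $2p^{k+1}-1$.
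Steinberger \cite[Theorems III.2.2 and III.2.3]{BMMS} computed that, up to sign, $D\bar\tau_k=\bar\tau_{k+1}$ in $\cA_*$, and $\beta D\bar\tau_k=\zeta_{k+1}$ for odd $p$.
By the Cartan formula, $D$ preserves the decomposables of $\cA_*$.
For odd $p$ so does $\beta D$, since a non-zero class $Q^iy$ with $|y|>0$ has degree at least $2$.

For a commutative ring spectrum $X$ with a circle action, put $X_s=\lim_{\mathbb{CP}^s}X$.
These are commutative ring spectra, with $X_0=X$ and $X^{hS^1}=\lim_sX_s$.

\begin{thm}[{Bruner--Rognes \cite[Theorem 1.2(a),(c) for $r=1$]{BR}}]\label{BR}
Let $X$ be $\THH$ of a commutative ring spectrum and let $x\in H_{2p^k-1}X$.
There is a class $\delta x\in H_{2p^k}X$ such that
$Dx-x(\delta x)^{p-1}$
lies in the image of $H_*X_s\to H_*X$ for every $s$.
\end{thm}

\begin{prop}\label{TC}
Let $r$ be a connective commutative ring spectrum with $\pi_0r=\ZZ$, such that $r\otimes F$ is bounded above for some non-zero finite $p$-torsion spectrum $F$.
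Then $\TC(r)\otimes V$ is $\Fp$-nilpotent for some non-zero finite $p$-torsion spectrum $V$.
\end{prop}

\begin{proof}
Let $X=\THH(r)$, and consider the maps of commutative ring spectra
\[
X_s\to X\to r\to\Fp.
\]
Let $x$ and $k$ be as in Lemma \ref{seed}, and view $x$ in $H_*X$ using the section $r\to X$.
The image of $Dx-x(\delta x)^{p-1}$ in $\cA_*$ is an indecomposable of degree $2p^{k+1}-1$.
By Theorem \ref{BR}, it lies in the image of $H_*X_s$ for every $s$.
This image is closed under $D$ and $\beta$.
It thus contains an indecomposable of degree $2p^j-1$ for each $j\geq k+1$ and, for odd $p$, one of degree $2p^j-2$ for each $j\geq k+2$.
So $X_s\to\Fp$ is $d$-full for $d=2p^{k+2}-2$, which does not depend on $s$.

The spectrum $X_s$ is $(-2s)$-connective.
We have $H_0X=\Fp$, and the kernel of $H_*X_s\to H_*X$ is nilpotent, since the skeletal filtration is finite and multiplicative.
By Lemma \ref{criterion}, each $X_s\otimes V_d$ is an $\Fp$-module.
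Therefore
\[
X^{hS^1}\otimes V_d\cong\fib\Big(\prod_sX_s\otimes V_d\to\prod_sX_s\otimes V_d\Big)
\]
is $\Fp$-nilpotent.
So is $X^{tS^1}\otimes V_d$, because $X^{tS^1}$ is an $X^{hS^1}$-module.
Finally, $\TC(r)$ is $p$-adically the fiber of a map $X^{hS^1}\to X^{tS^1}$ by \cite[Corollary 1.5]{NS}, and tensoring with $V_d$ inverts $p$-adic equivalences.
\end{proof}

\subsection{Algebraic K-Theory}

\begin{thm}\label{weak-QL}
Let $n\geq0$ and $R\in\CAlg(\Sp)$, and assume that $R\otimes F(n+1)$ is bounded above.
Then $\KK(\CC)\otimes F(n+2)$ is $\Fp$-nilpotent for every $\Perf(R)$-linear category $\CC$.
In particular, this holds for every $L_n^f$-local category.
\end{thm}

\begin{proof}
As $\KK(\CC)$ is a $\KK(R)$-module, it suffices to treat $\KK(R)$.
Let $r=\tau_{\geq0}R\times_{\pi_0R}\ZZ$.
The map $r\to R$ has bounded above fiber, so $r\otimes F(n+1)$ is bounded above.
By Dundas--Goodwillie--McCarthy \cite{DGM}, the map
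\[
\KK(r)\to\TC(r)\times_{\TC(\ZZ)}\KK(\ZZ)
\]
is a $p$-adic equivalence.
Proposition \ref{TC} applies to both $r$ and $\ZZ$.
Moreover, $\KK(\ZZ)\otimes F(2)$ is bounded, by the Quillen--Lichtenbaum conjecture for $\ZZ$ proved by Voevodsky and Rost \cite{Voevodsky}.
It is killed by a power of $p$, hence is $\Fp$-nilpotent.
Tensoring the three finite spectra together, we get a non-zero finite $p$-torsion spectrum $V$ for which $\KK(r)\otimes V$ is $\Fp$-nilpotent.
The same then holds for the $\KK(r)$-module $\KK(R)$.

By the thick subcategory theorem \cite{HS}, the finite $p$-local spectra $F$ for which $\KK(R)\otimes F$ is $\Fp$-nilpotent are those of type $\geq N$, for some finite $N$.
Suppose that $N>n+2$, and let $v$ be a $v_{N-1}$-self map of $F=F(N-1)$.
Since $N-2\geq n+1$, the spectrum $R\otimes F(N-2)$ is bounded above, so $L_{\TT(N-2)}R=0$.
Theorem \ref{known}(1) gives $\KK(R)\otimes F[v^{-1}]=0$.
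As $\KK(R)\otimes F$ is a compact $\KK(R)$-module, some power $v^a$ is null on it.
It is thus a retract of $\KK(R)\otimes F/v^a$, which is $\Fp$-nilpotent because $F/v^a$ has type $N$.
This contradicts the choice of $N$.
\end{proof}

\section{The Chromatic Decomposition}\label{sec-dec}

In this section we deduce the decomposition of semiadditive K-theory in Theorem \ref{decomposition}.
We then eliminate the lower factors in Theorems \ref{roots} and \ref{oriented}.
Throughout, $1\leq m\leq\infty$.

\subsection{Recollections}

A \emph{pre-$m$-commutative monoid} is a functor $Y\colon\Span(\Spm)^{\mathrm{op}}\to\Sp_{(p)}$.
It satisfies the \emph{Segal condition} if $Y(A)\to Y(*)^A$ is an equivalence for all $A$.
Those that do form the category $\tsadim$, and the inclusion has a left adjoint $\Lseg$.
The subcategory $\Sp_{\TT(k)}\subset\tsadim$ consists of the objects with $\TT(k)$-local values.

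Let $\CC$ be a small stable category with colimits indexed by $m$-finite $p$-spaces.
Restriction and left Kan extension make $A\mapsto\CC^A$ a functor on spans, naturally in $\CC$ \cite[Section 5]{BMS}.
Applying K-theory gives a pre-$m$-commutative monoid $\Kzm(\CC)\colon A\mapsto\KK(\CC^A)_{(p)}$.

\begin{prop}[{\cite{BMS}}]\label{recall}
\leavevmode
\begin{enumerate}
\item $\Km(\CC)\cong\Lseg\Kzm(\CC)$. If $L_{\TT(k)}\Kzm(\CC)$ satisfies the Segal condition, then $\Km(\CC)_{\TT(k)}\cong L_{\TT(k)}\KK(\CC)$.
\item For $A\in\Spm$, the endomorphism $|A|$ of $\Km(\CC)$ is induced by the endofunctor $M\mapsto\colim_AM$ of $\CC$.
\item If $Y\in\tsadim$, then the mapping spectrum $\hom(\Fp,Y(*))$ vanishes.
\item If $Y\in\tsadim$ and $Y\otimes F(n+2)=0$, then $Y\cong Y_{\TT(0)}\times\cdots\times Y_{\TT(n+1)}$.
\end{enumerate}
\end{prop}

These are Corollaries 6.10 and 6.14, Propositions 6.7 and 7.6, Lemma 8.3 and Lemma 8.2 of \cite{BMS}, respectively. The last two build on \cite{CSY21}.

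\subsection{The Decomposition}

\begin{thm}\label{decomposition}
Let $\CC$ be an $L_n^f$-local category with colimits indexed by $m$-finite $p$-spaces, for example $\CC_R$ for $R\in\Alg(\Sp_{\TT(n)})$. Then
\[
\Km(\CC)\cong\Km(\CC)_{\TT(0)}\times\cdots\times\Km(\CC)_{\TT(n)}\times L_{\TT(n+1)}\KK(\CC).
\]
\end{thm}

\begin{proof}
Each $\CC^A$ is $L_n^f$-local.
By Theorem \ref{weak-QL}, all values of $M=\Kzm(\CC)\otimes F(n+2)$ are $\Fp$-nilpotent.
Let $Y\in\tsadim$.
The mapping spectrum $\hom(M,Y)$ is a limit of spectra of the form $\hom(M(A),Y(*)^{A'})$, which vanish by Proposition \ref{recall}(3).
Hence
\[
\Km(\CC)\otimes F(n+2)\cong\Lseg M=0,
\]
and Proposition \ref{recall}(4) gives a product decomposition.
The last factor is identified by Theorem \ref{known}(2) and Proposition \ref{recall}(1).
\end{proof}

\subsection{Vanishing of the Lower Factors}

We follow the method of \cite[Sections 7 and 8]{BMS}, which is to compute a cardinality in two ways.
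Suppose that $|A|$ acts on $\Km(R)$ as an integer $d$. It then acts as $d$ on each factor.
If $k\geq1$, $p\mid d$ and $|A|$ is invertible on $\Sp_{\TT(k)}$, then $p$ is invertible on the $p$-complete spectrum $\Km(R)_{\TT(k)}$, which must vanish.
Likewise, the rational factor vanishes if $d$ differs from the rational cardinality of $A$.
For $A=\BB^jC_p$ the latter is $p^{(-1)^j}$.

Recall that $R[\BB^nC_p]\cong R\times R[\omega_p^{(n)}]$, and that $R$ has \emph{(height $n$) $p$-th roots of unity} if $R[\omega_p^{(n)}]\cong R^{p-1}$ as $R$-algebras \cite[Definition 7.17]{BMS}.
At $p=2$, every $\TT(n)$-local ring has this property \cite[Example 7.21]{BMS}.

\begin{thm}\label{roots}
Let $R\in\Alg(\Sp_{\TT(n)})$ have (height $n$) $p$-th roots of unity, and let $m\geq n\geq1$. Then
\[
\Km(R)^\wedge_p\cong L_{\TT(n+1)}\KK(R).
\]
If $m>n$ or $n$ is odd, then $\Km(R)$ is already $p$-complete.
\end{thm}

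\begin{proof}
By \cite[Propositions 7.23 and 7.24]{BMS}, the functor $\colim_{\BB^nC_p}$ on $\CC_R$ is the sum of $p$ copies of the identity.
So $|\BB^nC_p|$ acts on $\Km(R)$ as $p$.
For $k\leq n$ it is invertible on $\Sp_{\TT(k)}$, which has semiadditive height $k$ \cite[Theorem 4.4.5]{CSY21}.
Hence the factors with $1\leq k\leq n$ in Theorem \ref{decomposition} vanish.
The rational factor is killed by $p$-completion, and it vanishes for odd $n$ since $p\neq p^{-1}$.

If $m>n$, we may also use $\BB^{n+1}C_p$. This space is $\TT(n)$-acyclic, so its cardinality acts on $\Km(R)$ as $1\neq p^{\pm1}$, and again the rational factor vanishes.
\end{proof}

\begin{thm}\label{oriented}
Let $n\geq1$, let $R_0$ be a $\TT(n)$-local $\mathbb{E}_2$-ring admitting a homotopy ring map from $\MU$, and let $R\in\Alg(\LMod_{R_0}(\Sp_{\TT(n)}))$.
Then $\Km(R)\cong L_{\TT(n+1)}\KK(R)$ for every $m\geq1$.
\end{thm}

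\begin{proof}
We work $\TT(n)$-locally, and write $\cMU=L_{\TT(n)}\MU\cong L_{\KK(n)}\MU$.
Let $G_1=C_p$ and $G_{k+1}=G_k\wr C_p$.
We claim that $\cMU[\BB G_k]$ is a free module on $d_k$ generators of even degree, where
\[
d_1=p^n,\qquad d_{k+1}=\frac{d_k^p-d_k}{p}+p^nd_k.
\]
For $k=1$ this follows from Weierstrass preparation for the $p$-series and duality.
Next, $\cMU[\BB G_{k+1}]$ is the $C_p$-orbits of the $p$-th tensor power of $\cMU[\BB G_k]$ over $\cMU$.
Expand this power in a basis.
Each of the $(d_k^p-d_k)/p$ free orbits of monomials contributes an even shift of $\cMU$.
Each of the $d_k$ fixed monomials contributes an even shift of $\cMU[\BB C_p]$, by the Thom isomorphism.
This proves the claim.
By induction, the $p$-adic valuation of $d_k$ is $n-k+1$ for $1\leq k\leq n$, so $p\mid d_k$ in this range.

The homotopy ring map $\cMU\to R_0$ gives a map of monads on the homotopy category of $\Sp_{\TT(n)}$.
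It therefore gives a functor $\cMU\otimes X\mapsto R_0\otimes X$ between the homotopy categories of induced modules.
So $R_0[\BB G_k]$ is also free on $d_k$ even generators.
It follows that the functor $\colim_{\BB G_k}\cong-\otimes_{R_0}R_0[\BB G_k]$ on $\CC_R$ is a sum of $d_k$ even shifts of the identity.
By additivity, $\Sigma^2$ induces the identity on K-theory, naturally in the category.
Thus $|\BB G_k|$ acts on $\Km(R)$ as $d_k$.

On the other hand, $|\BB G_k|$ is invertible in the Lubin--Tate spectrum $\mathrm{E}_k$ by \cite[Proposition 8.17]{BMS}.
It is then invertible in $\Sph_{\TT(k)}$, as base change to $\mathrm{E}_k$ is nil-conservative \cite[Corollary 5.1.17]{CSY22}.
So the factors with $1\leq k\leq n$ vanish.
The rational factor vanishes since $d_1\neq p^{-1}$.
\end{proof}

\section{A Factor of Height One}\label{sec-counter}

In this section we prove Theorem \ref{counterexample}.
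We fix $n\geq1$ and $1\leq m\leq\infty$, and assume throughout that
\begin{equation}\label{assumption}
p\text{ is odd}\qquad\text{or}\qquad m<n.
\end{equation}

The plan is to map $\Kzm(\CC_R)$ non-trivially to a $\TT(1)$-local pre-$m$-commutative monoid that satisfies the Segal condition.
For a category $\DD$ of height $n$, the functor $A\mapsto L_{\TT(1)}\KK((\DD^A)_\QQ)$ does not satisfy it, because rationalization does not commute with passing to local systems.
However, the error is supported on the non-zero points of certain finite group schemes.
We let a cyclic group of order prime to $p$ act on these with no non-zero fixed points, and localize K-theory so as to remove the error.
This is the mechanism of Segal's localization theorem in equivariant K-theory \cite{Segal}.
An Adams operation of infinite order then guarantees that something survives the localization.

\subsection{Equivariant Modules over Lubin--Tate Theory}

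Let $q=p^n$ and $W=W(\Fq)$.
Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\Fq$, and let $\mathfrak{m}\subset E_0$ be the maximal ideal.
Inside the subgroup $W^\times$ of the Morava stabilizer group, consider the discrete group
\[
\Gamma=C\times\psi^{\ZZ},\qquad C=\mu_{q-1}(W),\qquad \psi=1+p.
\]
By the Goerss--Hopkins--Miller theorem it acts on the commutative ring spectrum $E$.
The action on $E_*$ is $W$-linear, and $\psi$ acts on $E_{2k}$ as $(1+p)^{\pm k}$, the sign being a matter of convention.

\begin{defn}
Let $\DD=\Perf(E)^{h\Gamma}$.
\end{defn}

The perfect $E$-modules are the dualizable $\KK(n)$-local ones \cite[Proposition 10.11]{Mathew}.
So $\DD$ is the subcategory of dualizable objects of the $\infty$-semiadditive category $\widehat\DD=\Mod_E(\Sp_{\KK(n)})^{h\Gamma}$.
It is closed under limits and colimits indexed by $\pi$-finite $p$-spaces, as $\Perf(E)$ is \cite[Proposition 4.15]{BMS}.
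The group $\Gamma$ has $p$-local cohomological dimension $1$, so
\begin{equation}\label{maps}
\pi_0\hom_\DD(\unit,Z)\cong(\pi_0Z)^\Gamma\qquad\text{whenever }\pi_1Z=0.
\end{equation}

Let $\widehat C=\hom(C,W^\times)$.
An element of a $W[C]$-module has \emph{weight} $\chi\in\widehat C$ if $C$ acts on it through $\chi$.
Since $p\nmid|C|$, every $W[C]$-module is the sum of its weight spaces.
In the same way, the permutation object $\bigoplus_CE\in\DD$ splits into invertible objects $\unit(\chi)$.
Here $\unit(\chi)$ is free over $E$ on a $\psi$-fixed generator of degree $0$ and weight $\chi$.
By \eqref{maps}, if $\pi_1Z=0$ then maps $\unit(\chi)\to Z$ correspond to $\psi$-fixed elements of weight $\chi$ in $\pi_0Z$.
In particular $\unit(\chi)\otimes\unit(\chi')\cong\unit(\chi\chi')$, and we get a ring map $\ZZ[\widehat C]\to\KK_0(\DD)$.

\begin{defn}
Let
$\theta=\prod_{\chi\neq1}(1-\chi)\in\ZZ[\widehat C]$ and $e=\theta/|C|\in\ZZ_{(p)}[\widehat C]$.
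\end{defn}

Viewed as a function on $C$, the element $\theta$ equals $|C|$ on the generators and $0$ elsewhere.
So $e$ is idempotent.
It is divisible by $1-\chi$ for each $\chi\neq1$, and hence by any product of such elements.

\begin{prop}\label{nonzero}
The image of $e$ in $\pi_0L_{\TT(1)}\KK(\DD_\QQ)$ is non-zero.
\end{prop}

\begin{proof}
Write $E_0=W[[u_1,\dots,u_{n-1}]]$, with each $u_i$ of some weight $\chi_i$, and let
\[
\bar E=\bigotimes_i\cofib\big(u_i\colon\unit(\chi_i)\to\unit\big)\in\DD.
\]
Then $\pi_*\bar E=E_*/(u_1,\dots,u_{n-1})$, and $\Gamma$ acts trivially on $\pi_0\bar E=W$.

For $Z\in\DD$, let $\bar Z$ be the underlying spectrum of $Z\otimes\bar E$ with $p$ inverted.
This is a $\QQ_p$-module spectrum with a $\Gamma$-action.
Each $\pi_k\bar Z$ is finite dimensional, since $\pi_k(Z\otimes\bar E)$ is finitely generated over $E_0$ and is killed by a power of each $u_i$.
Define an exact functor from $\DD$ to $\QQ_p$-module spectra by
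\[
\Theta(Z)=\fib\big(\bar Z^{hC}\to\bar Z^{hC}[(\psi-1)^{-1}]\big),
\]
where $\psi$ stands for the operator given by the group action.
Then $\pi_k\Theta(Z)$ is the generalized $1$-eigenspace of $\psi$ on $(\pi_k\bar Z)^C$.
The periodicity $\pi_k\bar Z\cong\pi_{k+2}\bar Z$ multiplies the eigenvalues of $\psi$ by $(1+p)^{\pm1}$, which is not a root of unity.
So the eigenvalue $1$ occurs in only finitely many degrees, and $\Theta$ induces an exact functor $\DD_\QQ\to\Perf(\QQ_p)$.

We have $\Theta(\unit)=W[1/p]$, and $\Theta(\unit(\chi))=0$ for $\chi\neq1$.
The coefficient of the trivial character in $\theta$ is its average over $C$, which is the number $\varphi(q-1)$ of generators.
Hence $\Theta$ sends $\theta$ to the non-zero integer $n\varphi(q-1)\in\KK_0(\QQ_p)$.
This integer remains non-zero in $\pi_0L_{\TT(1)}\KK(\QQ_p)$, since that ring maps to $\pi_0L_{\TT(1)}\KK(\overline{\QQ}_p)$, which is $\ZZ_p$ by Suslin's theorem.
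\end{proof}

\subsection{Localization for Eilenberg--MacLane Spaces}

The next lemma is the only place where \eqref{assumption} is used.

\begin{lem}\label{weights}
Let $1\leq j\leq m$, and let $S$ be one of the augmented commutative algebras $\unit[\BB^jC_p]$ and $\unit^{\BB^jC_p}$ in $\DD$.
Then $\pi_1S=0$, the element $\psi$ acts trivially on $\pi_0S$, and the augmentation ideal of $\pi_0S$ is generated by finitely many elements of non-trivial weights.
\end{lem}

\begin{proof}
Let $H_j=\pi_0(\unit[\BB^jC_p])$.
We use the computation of Ravenel--Wilson \cite[Theorem 9.2]{RW}, which holds also at $p=2$ by \cite[Appendix]{JW}.
First, the Morava K-theory of $\BB^jC_p$ is even and finite dimensional.
So the two algebras are mutually dual finite free $E$-modules on generators of degree $0$.
Second, the dual of $H_1/\mathfrak{m}$ is $\Fq[x]/(x^q)$. Let $a_{(i)}$ be the element of the dual basis corresponding to $x^{p^i}$.
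Then the algebra $H_j/\mathfrak{m}$ is generated by the classes
\[
a_{(i_1)}\circ\cdots\circ a_{(i_j)},\qquad 0\leq i_1<\cdots<i_j<n,
\]
where $\circ$ is induced by the cup product, and is therefore $\Gamma$-equivariant.

The element $\psi$ fixes $E_0$ and acts on the formal group as multiplication by $(1+p)^{\pm1}$, which is the identity on its $p$-torsion.
So it acts trivially on $H_1$.
By Nakayama's lemma, $H_j$ is generated as an $E_0$-algebra by circle products of elements of $H_1$.
Hence $\psi$ acts trivially on $H_j$ and on its dual.

Let $\omega$ be the weight of $a_{(0)}$. As $c\in C$ scales $x$ by $c^{\pm1}$, the character $\omega$ generates $\widehat C$, and the displayed class has weight $\omega^{p^{i_1}+\cdots+p^{i_j}}$.
The exponent is positive and at most $(q-1)/(p-1)$.
It equals $q-1$ only if $p=2$ and $j=n$, which \eqref{assumption} excludes.
Thus all generators have non-trivial weight.

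Consider the finite commutative group scheme $\mathbb{H}=\Spec(H_j/\mathfrak{m})$ over $\Fq$.
The fixed subgroup $\mathbb{H}^C$ is cut out by the elements of non-trivial weight, so it is trivial.
As $\mathbb{H}$ is killed by $p$, this subgroup is the image of the idempotent $|C|^{-1}\sum_{c\in C}c\in\End(\mathbb{H})$.
This idempotent is therefore zero, and so it is zero on the Cartier dual of $\mathbb{H}$ as well.
Hence for both choices of $S$, the augmentation ideal of $\pi_0S/\mathfrak{m}$ is generated by elements of non-trivial weights.
We lift them to elements of the same weights in the augmentation ideal of $\pi_0S$, and conclude by Nakayama's lemma.
\end{proof}

For a pointed space $i\colon*\to A$, we write $\unit_A$ for the unit of $\DD^A$, and $i_!\colon\DD\to\DD^A$ for the left adjoint of $i^*$.

\begin{prop}\label{localization}
Let $A=\BB^jC_p$ with $1\leq j\leq m$.
There is an object $U\in(\DD^A)_\QQ$, which is a retract of $i_!\unit$, such that
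\[
e[U]=e[\unit_A]\quad\in\KK_0((\DD^A)_\QQ)_{(p)}.
\]
If $j\geq2$, then moreover $e[i_!\unit]=e[\unit_A]$.
\end{prop}

\begin{proof}
Let $\alpha\colon i_!\unit\to\unit_A$ be the counit, and let $\gamma\colon\unit_A\to i_*\unit\cong i_!\unit$ be the unit followed by the inverse of the norm.
By base change, $i^*(\alpha\gamma)$ is the cardinality $|\Omega A|$.
By \eqref{maps} and \cite[Lemma 5.3.3]{CSY22}, this is the integer $d=p^{\binom{n-1}{j-1}}$.
Naturality of the counit gives $\alpha\gamma\alpha=d\alpha$.
Hence $\alpha\gamma/d$ and $\gamma\alpha/d$ are idempotents in $(\DD^A)_\QQ$, and they have the same image $U$ up to equivalence.
It remains to show that $e[(1-\varepsilon)Z]=0$ in the following two cases.
\begin{enumerate}
\item $Z=\unit_A$, $\varepsilon=\alpha\gamma/d$ and $S=\unit^A$.
\item $Z=i_!\unit$, $\varepsilon=\gamma\alpha/d$ and $S=\unit[\Omega A]$, for $j\geq2$.
\end{enumerate}
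In each case $S$ is the $\widehat\DD$-valued endomorphism algebra of $Z$, and Lemma \ref{weights} applies to it.
We can thus view $d\varepsilon$ as an element of $(\pi_0S)^\Gamma$.
Its augmentation is $d$.
In the first case this is the equation $i^*(\alpha\gamma)=d$.
In the second, the equivalence $\widehat\DD^A\cong\Mod_S(\widehat\DD)$ identifies $\alpha$ with the augmentation $S\to\unit$, so it follows from $\alpha\gamma\alpha=d\alpha$.

By Lemma \ref{weights}, we can write $d(1-\varepsilon)=\sum_lf_lg_l$, with $f_l$ of weight $\chi_l\neq1$.
Projecting to the trivial weight, we may assume that $g_l$ has weight $\chi_l^{-1}$.
All these elements are fixed by $\psi$.
Let $\mathcal{P}\subset\Mod_S(\widehat\DD)$ be the thick subcategory generated by the modules $S\otimes\unit(\chi)$.
It is symmetric monoidal, and it contains the Koszul complex
\[
N=\bigotimes_l\cofib\big(f_l\colon S\otimes\unit(\chi_l)\to S\big),
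\]
where the tensor product is over $S$.
The square of $f_l$ acts as zero on the cofiber of $f_l$.
So each $f_lg_l$, and hence $d(1-\varepsilon)$, acts nilpotently on $N$.
As $1-\varepsilon$ is idempotent, $N\otimes_S(1-\varepsilon)S=0$ in $\mathcal{P}_\QQ$. Therefore
\[
\prod_l(1-\chi_l)\cdot[(1-\varepsilon)S]=0\quad\in\KK_0(\mathcal{P}_\QQ),
\]
which gives $e[(1-\varepsilon)S]=0$.
We finish by applying the exact functor $-\otimes_SZ\colon\mathcal{P}_\QQ\to(\DD^A)_\QQ$, which commutes with tensoring by the $\unit(\chi)$.
\end{proof}

\subsection{The Segal Condition}

The assignment $X\mapsto L_{\TT(1)}\KK((\DD^X)_\QQ)$ is a pre-$m$-commutative monoid.
The autoequivalences $\unit(\chi)\otimes-$ of $\DD$ act on it, and so $\theta$ defines an endomorphism of it.

\begin{defn}
Let $\Psi$ be the pre-$m$-commutative monoid
$\Psi(X)=L_{\TT(1)}\KK((\DD^X)_\QQ)[\theta^{-1}]$.
\end{defn}

Since $e$ is idempotent, $\Psi(X)$ is the direct summand $e\,L_{\TT(1)}\KK((\DD^X)_\QQ)$, and in particular it is $\TT(1)$-local.
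To check the Segal condition we use a reduction from \cite{BMCSY}, whose proof we recall.

\begin{lem}\label{reduction}
Let $m$ be finite, and let $\Phi$ be a functor between $m$-semiadditive categories.
Assume that $\Phi$ preserves finite products, and limits of constant diagrams of shape $\BB^jC_p$ for $1\leq j\leq m$.
Then $\Phi$ preserves all limits indexed by $m$-finite $p$-spaces.
\end{lem}

\begin{proof}
Assume inductively that $\Phi$ preserves limits, equivalently colimits, indexed by $(j-1)$-finite $p$-spaces.
A connected $j$-finite $p$-space is an iterated fibration of spaces $\BB^lC_p$ with $l\leq j$, so it suffices to treat a diagram $Z$ of shape $A=\BB^jC_p$.
By the inductive hypothesis and \cite[Section 3.2]{CSY22}, the composite
\[
\colim\Phi Z\to\Phi(\colim Z)\cong\Phi(\lim Z)\xrightarrow{\ b\ }\lim\Phi Z
\]
is the norm map. So $b$ has a section.
For constant $Z$ all the maps are equivalences, which implies that $\Phi$ commutes with integration of $A$-indexed families of morphisms.

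For general $Z$, the triangle identities show that the identity of $\lim Z$ is the integral over $a\in A$ of the maps $\lim Z\to Z_a\to\colim Z\cong\lim Z$.
So the identity of $\Phi(\lim Z)$ is the integral of the maps $\Phi(\lim Z)\to\Phi Z_a\to\Phi(\lim Z)$.
This integral factors through $b$, so $b$ also has a retraction.
\end{proof}

\begin{prop}\label{segal}
$\Psi$ satisfies the Segal condition.
\end{prop}

\begin{proof}
We may assume that $m$ is finite.
The category $\Span(\Spm)^{\mathrm{op}}$ is $m$-semiadditive \cite{Harpaz}, and in it the limit of the constant $A$-shaped diagram on $X$ is $X\times A$.
The functor $\Psi$ takes disjoint unions to products.
By Lemma \ref{reduction}, it suffices to show that
\[
\Psi(X\times A)\to\Psi(X)^A
\]
is an equivalence for $X\in\Spm$ and $A=\BB^jC_p$ with $1\leq j\leq m$.
Put $\MM=\DD^X$, and note that $\pi_*\Psi(X\times A)$ is a module over $e\,\KK_0((\DD^A)_\QQ)_{(p)}$.

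Suppose that $j\geq2$.
Then $A$ is $\TT(1)$-acyclic, so we must show that $i^*\colon\Psi(X\times A)\to\Psi(X)$ is an equivalence.
It has a section, given by the constant diagram functor.
By the projection formula, $i_!i^*$ acts on $\pi_*\Psi(X\times A)$ as multiplication by $e[i_!\unit]$.
This is the identity by Proposition \ref{localization}, so $i^*$ is also injective on homotopy groups.

Suppose that $j=1$.
Let $\NN\subset(\MM^A)_\QQ$ be the thick subcategory generated by the induced objects $i_!M$ for $M\in\MM$, and consider
\[
\NN\xrightarrow{\ \iota\ }(\MM^A)_\QQ\xrightarrow{\ \rho\ }(\MM_\QQ)^A.
\]
The composite $\rho\iota$ is fully faithful, by the adjunction $i_!\dashv i^*$.
It is essentially surjective, because in a rational category every object with a $C_p$-action is a retract of an induced one.
Now apply $e\,L_{\TT(1)}\KK$.
The functor $U\otimes-$ of Proposition \ref{localization} factors through $\iota$ and induces the identity on homotopy groups, so $\iota$ induces a surjection.
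As $\rho\iota$ is an equivalence, both $\iota$ and $\rho$ induce equivalences.
Finally, Theorem \ref{known}(2) at height $0$ gives
\[
\Psi(X\times A)\cong e\,L_{\TT(1)}\KK((\MM_\QQ)^A)\cong e\,L_{\TT(1)}\KK(\MM_\QQ)^A=\Psi(X)^A.\qedhere
\]
\end{proof}

\begin{thm}\label{counterexample}
Let $n\geq1$ and $1\leq m\leq\infty$, and assume that $p$ is odd or that $m<n$.
Let $R\in\Alg(\Sp_{\TT(n)})$ admit a ring map to $E^{h\Gamma}$, for example $R=\Sph_{\TT(n)}$ or $R=\Sph_{\KK(n)}$.
Then $\Km(R)_{\TT(1)}\neq0$.
\end{thm}

\begin{proof}
Base change to $E$ defines an exact functor $\CC_R\to\DD$, which preserves colimits indexed by $\pi$-finite $p$-spaces and sends $R$ to $\unit$.
We obtain maps of pre-$m$-commutative monoids
\[
\Kzm(\CC_R)\to\Kzm(\DD)\to\Psi.
\]
The composite sends $[R]$ to $e\in\pi_0\Psi(*)$, which is non-zero by Proposition \ref{nonzero}.
By Proposition \ref{segal}, the target lies in $\Sp_{\TT(1)}\subset\tsadim$.
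By Proposition \ref{recall}(1), the composite thus factors through $\Km(R)_{\TT(1)}$, which is therefore non-zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
If $p=2$ and $m\geq n$, then Theorem \ref{roots} applies to every $R$.
Otherwise \eqref{assumption} holds.
By Theorems \ref{decomposition} and \ref{counterexample}, the spectrum $\Km(\Sph_{\KK(n)})^\wedge_p$ then has a non-zero $\TT(1)$-local summand, so it is not $\TT(n+1)$-local.
\end{proof}

\end{document}
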